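\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Aut}{\mathrm{Aut}}

\title{Local-to-global rigidity of affine buildings: the classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which thick, locally finite affine buildings with a cocompact automorphism group are local-to-global rigid. An irreducible one is rigid if and only if it is a tree, or has dimension $2$ and a discrete automorphism group, or has dimension at least $3$ and comes from a local field of characteristic $0$. A product is rigid if and only if its factors are. In particular the building of $\SL(3,\Q_p)$ is not rigid: for every $R$, a continuum of buildings have the same balls of radius $R$ as it does. This settles the case left open by de la Salle and Tessera, and extends their theorem from type $\widetilde A$ to all types.
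\end{abstract}

\maketitle

A graph $Y$ is \emph{$R$-locally $X$} if each of its balls of radius $R$ is isomorphic to a ball of radius $R$ in $X$. Following Benjamini and Georgakopoulos (see \cite{G,ST19}), one says that $X$ is \emph{local-to-global rigid} (LG-rigid) if, for some $R$, it covers all the graphs that are $R$-locally $X$. De la Salle and Tessera \cite{ST16} studied this property for the $1$-skeleton $X_d(K)$ of the building of type $\widetilde A_{d-1}$ over a non-archimedean local (skew) field $K$. They proved that it fails for $d\geq 3$ in positive characteristic, and holds for $d\geq 4$ in characteristic $0$. Their proof of rigidity relies on the classification of affine buildings, which is not available for $d=3$. Escalier \cite{E}, who extended the rigidity statement to torsion-free lattices of $\SL(d,K)$, records the case $d=3$ as open.

We show that $X_3(K)$ is never LG-rigid, and we treat all the other types as well. In this paper a \emph{building} is a thick, locally finite affine building, which we identify with its $1$-skeleton. A graph is \emph{cocompact} if its automorphism group has finitely many orbits of vertices. By a theorem of Tits, an irreducible building of dimension at least $3$ is the Bruhat-Tits building of a simple algebraic group over a local field.

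\begin{thm}\label{thm:main}
An irreducible cocompact building $X$ is LG-rigid if and only if one of the following holds:
\begin{itemize}
\item $X$ has dimension $1$;
\item $X$ has dimension $2$ and $\Aut(X)$ is discrete;
\item $X$ has dimension at least $3$ and its local field has characteristic $0$.
\end{itemize}
An arbitrary cocompact building is LG-rigid if and only if all its irreducible factors are.
\end{thm}

The main new phenomenon occurs in dimension $2$. The next statement covers all Bruhat-Tits buildings of types $\widetilde A_2$, $\widetilde C_2$ and $\widetilde G_2$, but it does not assume that $X$ has an algebraic origin.

\begin{thm}\label{thm:dim2}
Let $X$ be an irreducible cocompact building of dimension $2$ such that $\Aut(X)$ is not discrete. For every $R$ there are $2^{\aleph_0}$ pairwise non-isomorphic buildings, of the same type as $X$, that are $R$-locally $X$.
\end{thm}

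The rigidity of trees and of buildings with a discrete automorphism group is contained in \cite{ST19}. For the other irreducible buildings, the proof has three parts.
\begin{enumerate}[(i)]
\item\label{it:two} A building of dimension $2$ can be cut along a tree and glued back by an automorphism of this tree. Look at a level of the tree with $N$ points. If $\Aut(X)$ is not discrete, the regluings that do not alter the $R$-balls induce at least $e^{cN}$ permutations of this level. Those that produce a given pointed building induce only $e^{o(N)}$.
\item\label{it:zero} In higher dimension, a large ball of a $p$-adic building bounds the ramification index of the field of any building with the same balls. This leaves finitely many candidates.
\item\label{it:p} Every Bruhat-Tits building of positive characteristic and dimension at least $3$ is a limit of $p$-adic ones.
\end{enumerate}

Buildings of dimension $2$ have long been known to be flexible. Ronan \cite{Ron86} constructs them with prescribed links, and Barr\'e and Pichot \cite{BP07,BP13} study the space of $\widetilde A_2$-buildings and use surgery on such complexes. The issue in (\ref{it:two}) is to control \emph{all} the balls of an arbitrary radius while changing the isomorphism class. Parts (\ref{it:zero}) and (\ref{it:p}) follow the plan of \cite{ST16}, which combines Tits's local characterization of buildings with the close local fields of Krasner and Deligne \cite{D}. In \cite{ST16} the balls are described by modules over residue rings, and we need other arguments for general groups. Results close to (\ref{it:p}) are Ganapathy's congruences between parahoric group schemes \cite{Ga} and, in rank one, Stulemeijer's work \cite{St} on Chabauty limits.

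Here is what Theorem \ref{thm:main} says for algebraic groups.

\begin{cor}
Let $\bG$ be a semisimple group over a commutative non-archimedean local field $K$. In characteristic $0$, the building of $\bG$ is LG-rigid if and only if no almost $K$-simple factor of $\bG$ has $K$-rank $2$. In positive characteristic, it is LG-rigid if and only if all these factors have $K$-rank at most $1$.
\end{cor}

Mumford's torsion-free lattice \cite{M} acts simply transitively on the vertices of $X_3(\Q_2)$. In contrast with \cite{E}, we therefore obtain the following.

\begin{cor}
Some torsion-free cocompact lattice in $\PGL(3,\Q_2)$ has a Cayley graph that is not LG-rigid.
\end{cor}

We do not claim that the buildings in Theorem \ref{thm:dim2} are themselves cocompact.

\section{Buildings}

\subsection{Graphs}
Graphs are connected, locally finite and simple, and isomorphisms of balls are understood to match the centres. A graph is \emph{$k$-simply connected} if filling in its cycles of length at most $k$ produces a simply connected complex. In general, the $1$-skeleton of the universal cover of this complex is called the \emph{$k$-universal cover}. We use the following facts about a cocompact graph $X$.
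\begin{enumerate}
\item[(G1)] If $X$ is $k$-simply connected, then it is LG-rigid if and only if, for some $R$, every $k$-simply connected graph that is $R$-locally $X$ is isomorphic to $X$ \cite[Proposition 1.5]{ST19}.
\item[(G2)] If $X$ is a tree, or if $X$ is $k$-simply connected and $\Aut(X)$ is discrete, then $X$ is LG-rigid \cite[Theorems C and E]{ST19}.
\item[(G3)] For every $r$ there is $R$ such that every automorphism of a ball $B(x,R)$ agrees on $B(x,r)$ with an automorphism of $X$. If $X'$ is cocompact and not isomorphic to $X$, then for large $R$ no $R$-ball of $X'$ is isomorphic to an $R$-ball of $X$.
\end{enumerate}
Both assertions in (G3) follow from a diagonal argument.

\subsection{Affine buildings}
We refer to \cite{AB,Ronan} for buildings and to \cite{BH} for CAT(0) spaces. Let $X$ be an irreducible building, with its complete system of apartments and its Weyl distance $\delta$. It is a flag complex and a CAT(0) space, so its graph is $3$-simply connected. We recall three standard facts.
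\begin{enumerate}
\item[(B1)] Let $\sigma$ be a chamber of an apartment $A$, and $\rho\colon X\to A$ the retraction centred at $\sigma$. It preserves types and maps each apartment containing $\sigma$ isometrically onto $A$. Two chambers $c,c'$ lie in an apartment together with $\sigma$ if and only if $\delta(c,c')=\delta(\rho c,\rho c')$ \cite[Theorem 3.6]{Ronan}.
\item[(B2)] By thickness, every half-apartment is the intersection of two apartments. This can be iterated. Let $H_1,\dots,H_j$ be successive parallel walls of an apartment, and $D$ the half-apartment bounded by $H_1$ that does not contain the other $H_i$. Branching at each wall in turn gives $2^j$ apartments containing $D$, any two of which intersect exactly in a half-apartment bounded by a copy of some $H_i$.
\item[(B3)] If $\dim X\geq 2$, the number of chambers on a panel depends only on the type of the panel. Consequently, the number of chambers $c''$ with prescribed $\delta(c,c'')$ and $\delta(c',c'')$ depends on the pair $(c,c')$ only through $\delta(c,c')$ \cite{P}.
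\end{enumerate}

\subsection{Being a building is a local property}
Let $M$ be an irreducible affine Coxeter matrix over a set $I$ with $|I|\geq 3$. Consider a simply connected simplicial complex, properly coloured by $I$, in which the link of each vertex of colour $i$ is a spherical building of type $M|_{I\setminus\{i\}}$. Tits proved that such a complex is a building of type $M$ (\cite{T81}, see also \cite[Theorem 4.9]{Ronan}). As in \cite{ST16}, the colouring can be recovered from the graph.

\begin{lem}\label{lem:local}
Let $X$ be an irreducible building of dimension at least $2$. A $3$-simply connected graph $Y$ that is $3$-locally $X$ is a building of the same type as $X$.
\end{lem}
\begin{proof}
View $Y$ as a simply connected flag complex, and let $I$ be the set of types of $X$. For a simplex $s$, consider the colourings by $I$ of the vertices of the chambers containing $s$ that are bijective on each of these chambers. Every bijective colouring of one such chamber extends uniquely to the others, because this is true in $X$. These sets of colourings thus form a local system on $Y$, which has a global section.

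On each ball of radius $2$, this global colouring is the type function of $X$ up to a permutation of $I$. To a chamber, attach the matrix whose $(i,j)$ entry, for $i\neq j$, is the diameter of the link of its face of cotype $\{i,j\}$. Two chambers with a common vertex have the same matrix. So the matrix is constant, and it is the Coxeter matrix of $X$ after renaming the colours. Tits's theorem applies.
\end{proof}

\subsection{Products}
The graph of a building $X$ with irreducible factors $X_1,\dots,X_k$ is the Cartesian product $X_1\times\dots\times X_k$. It is $4$-simply connected. Give an edge the colour $i$ if it comes from $X_i$.

Up to a permutation, this colouring is determined locally by the graph. Indeed, say that two edges $xy$ and $xz$ are related if $y$ and $z$ are adjacent, or if $x$ is their only common neighbour. The equivalence classes generated by this relation are the colour classes at $x$. For an edge $xx'$, the classes at $x$ and at $x'$ are matched as follows: the two classes containing $xx'$ correspond, and the others correspond by taking opposite sides in the $4$-cycles through $xx'$. In particular the graph $X$ determines its factors, and these are cocompact if $X$ is.

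\begin{lem}\label{lem:product}
If $X$ is cocompact and every $X_i$ is LG-rigid, then $X$ is LG-rigid.
\end{lem}
\begin{proof}
Let $Y$ be $4$-simply connected and $R$-locally $X$, with $R$ large. The rules above define $k$ classes of edges at each vertex of $Y$, and match them along edges. The matching is trivial around cycles of length at most $4$, as it is in $X$. We get a colouring of the edges of $Y$ which, on each ball of radius $R-5$, is that of $X$ up to a permutation.

Call the first colour red and all the others blue, and fix a vertex $y_0$. Let $Y_1$ and $Y'$ be the $4$-universal covers of the red and of the blue component of $y_0$. A red and a blue edge with a common vertex span a unique square, so a red and a blue path starting at $y_0$ span a unique grid. Pushing a red path across a blue edge preserves backtracks and cycles of length at most $4$, and likewise with red and blue exchanged. The far corner of the grid therefore defines a covering of graphs $Y_1\times Y'\to Y$. A cycle of length at most $4$ in $Y$ is red, blue, or one of the squares above, and in each case its lifts are closed. So the covering is an isomorphism. Repeating the argument in $Y'$ gives $Y\simeq Y_1\times\dots\times Y_k$, with every $Y_i$ $4$-simply connected.

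For each vertex $(y_1,\dots,y_k)$ there is a permutation $\tau$ such that $B(y_i,R-5)$ is isomorphic to an $(R-5)$-ball of $X_{\tau(i)}$ for all $i$. By (G3), applied with radius $R-6$, the isomorphism class of $X_{\tau(i)}$ does not change when we move to an adjacent vertex. After renumbering, $Y_i$ is thus $(R-5)$-locally $X_i$. We conclude by (G1), applied to each $X_i$ and then to $X$.
\end{proof}

\section{Buildings of dimension $2$}\label{sec:two}

In this section $X$ is as in Theorem \ref{thm:dim2}. We use the CAT(0) metric, scaled so that edges have length at most $1$, and $B(x,r)$ denotes an open ball for this metric. The building at infinity is a generalized $m$-gon with $m\in\{3,4,6\}$. We fix $R\geq 3$ and put $r=R+1$.

\subsection{Cutting and regluing}
Fix an apartment $A$ and a chamber $\sigma\subset A$, and let $\rho$ be as in (B1). Identify $A$ with $\R^2$ in such a way that the origin $o$ is interior to $\sigma$, and the horizontal axis $\ell$ is parallel to a wall and contains no vertex. The walls make angles with $\ell$ that are the multiples of $\pi/m$. Note that $\rho(x)$ is determined by the length and the initial direction of the geodesic $[o,x]$.

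Let $A^+$ and $A^-$ be the closed upper and lower half-planes, and put
\[X^\pm=\rho^{-1}(A^\pm),\qquad T=\rho^{-1}(\ell),\qquad T_s=\rho^{-1}(s,0),\qquad N(s)=|T_s|.\]
The set $T$ is the union of the geodesic rays that leave $o$ horizontally. It is a locally finite tree, which branches where it crosses edges of $X$. It is not convex in $X$. The homeomorphisms $a$ of $T$ such that $\rho a=\rho$ form a profinite group. For such an $a$, let
\[Y_a=(X^+\sqcup X^-)/\!\sim,\qquad\text{where } z\in T\subset X^+ \text{ is identified with } az\in T\subset X^-,\]
with its length metric. The map $\rho$ descends to a proper $1$-Lipschitz map $Y_a\to A$, so $Y_a$ is complete.

Call $a$ \emph{admissible} if for every $x\in X$ there is $g\in \Aut(X)$ such that
\begin{equation}\label{eq:adm}
\rho g=\rho \ \text{ on } B(x,r)\qquad\text{and}\qquad g=a\ \text{ on } B(x,r)\cap T.
\end{equation}
The set $\cA$ of admissible elements is stable under composition. It is closed, since $gx$ lies in the finite set $\rho^{-1}(\rho x)$ and hence $g$ lies in a compact subset of $\Aut(X)$. A closed submonoid of a profinite group is a subgroup, so $\cA$ is a compact group.

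\begin{lem}\label{lem:glue}
For $a\in\cA$, the space $Y_a$ is a building of the same type as $X$, and it is $R$-locally $X$. A geodesic of $X$ contained in $X^+$, or in $X^-$, is a geodesic of $Y_a$.
\end{lem}
\begin{proof}
Let $x\in X^+$ and let $g$ be as in \eqref{eq:adm}. Define $\iota\colon B(x,r)\to Y_a$ to be the identity on $B(x,r)\cap X^+$ and $g$ on $B(x,r)\cap X^-$. By \eqref{eq:adm}, this is a well-defined open local isometry, and $\rho\iota=\rho$. For $x\in X^-$ we use $a^{-1}$ to get a similar chart, which is the identity on the side of $X^-$. Hence $Y_a$ is locally CAT(0). The geodesic contraction of $X$ to $o$ preserves $X^\pm$ and commutes with $a$ on $T$, so $Y_a$ is contractible. By the Cartan-Hadamard theorem it is CAT(0). The last assertion follows, since local geodesics in a CAT(0) space are geodesics.

For the same reason, and because $B(x,r)$ is convex, $\iota$ is an isometric embedding. Its image is open and closed in $B(\iota x,r)$, so it is the whole ball. Define the open cells of $Y_a$ as the connected components of the preimages under $\rho$ of the open simplices of $A$. In $X$ this recipe gives the open simplices, so the charts preserve cells. Thus $Y_a$ is a simply connected flag complex whose graph is $R$-locally $X$, and Lemma \ref{lem:local} applies.
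\end{proof}

\subsection{There are many admissible regluings}
We first check that an automorphism of $X$ is detected on any branch of $T$.

\begin{lem}\label{lem:faithful}
Let $t$ be an interior point of a chamber $c$, and $u$ a direction at $t$ parallel to a wall. An automorphism $g$ of $X$ that fixes pointwise all the rays leaving $t$ in the direction $u$ is trivial.
\end{lem}
\begin{proof}
For $i\in\Z/2m\Z$, let $V_i$ be the set of vertices at infinity $\xi$ such that the initial direction of $[t,\xi)$ is $u$ rotated by $i\pi/m$. These sets partition the vertices at infinity, and $g$ fixes $V_0$ pointwise.

Assume that $g$ fixes $V_i$ pointwise, and let $\xi\in V_{i+1}$. In an apartment containing $[t,\xi)$, choose a wall parallel to $[t,\xi)$ that is crossed by the ray from $t$ towards $V_i$. Let $D$ be the side of this wall containing $c$. Two apartments with intersection $D$ provide two distinct neighbours of $\xi$ in $V_i$. Since $m\geq 3$, these have no other common neighbour, so $g\xi=\xi$. By induction $g$ fixes the building at infinity. It also fixes $t$, so it is trivial.
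\end{proof}

Choose $s_0>0$ such that the translation by $(s_0,0)$ belongs to the affine Weyl group.

\begin{prop}\label{prop:many}
There is $k>0$ such that, for every positive multiple $s$ of $s_0$, the group $\cA$ induces at least $2^{N(s)}$ permutations of $T_{s+k}$.
\end{prop}
\begin{proof}
For $t\in T_s$ let $T(t)=\{z\in X: t\in[o,z]\}$ be the branch of $T$ above $t$. Suppose that $g\in\Aut(X)$ fixes $B(t,5r)$ pointwise. If a geodesic $[o,y]$ meets this ball at a point $y'$, then $[o,y']\cup g[y',y]$ is a local geodesic, hence a geodesic. Therefore
\begin{equation}\label{eq:shadow}
[o,y]\cap B(t,5r)\neq\emptyset\quad\Longrightarrow\quad \rho(gy)=\rho(y),
\end{equation}
and $g$ preserves $T(t)$. Let $a$ be equal to $g$ on $T(t)$ and to the identity on the rest of $T$. We claim that $a$ is admissible.

Let $B$ be a ball of radius $r$. If $B$ misses $T(t)$, the identity satisfies \eqref{eq:adm}. Otherwise pick $z\in B\cap T(t)$; we show that $g$ satisfies \eqref{eq:adm}. For $y\in B$ we have $d(y,z)<2r$, so by convexity of the metric $[o,y]$ passes within $2r$ of $t$. By \eqref{eq:shadow}, $\rho g=\rho$ on $B$.

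It remains to see that $g$ fixes every $y\in (B\cap T)\setminus T(t)$. Let $b$ be the last common point of $[o,y]$ and $[o,z]$, so that $t\in[b,z]$. If $y\neq b$, the angle at $b$ between $y$ and $z$ is at least $\pi/3$. Indeed, either $b=o$ and this angle is $\pi$, or the two geodesics enter different chambers along an edge, with which each makes an angle at least $\pi/m\geq \pi/6$. By the CAT(0) inequality $d(y,z)\geq \frac{\sqrt3}{2}d(b,z)$, and this also holds if $y=b$. Hence $d(t,z)<3r$ and $d(t,y)<5r$. The claim is proved.

Since $\Aut(X)$ is not discrete, we can take $g\neq 1$. By Lemma \ref{lem:faithful}, it moves a point of $T(t)\cap T_{s+k}$ for some $k$, and then for all larger $k$. Let $c$ be the chamber containing $t$. As $s$ is a multiple of $s_0$, the point $t$ and the direction of $T(t)$ are the images of $o$ and of the positive horizontal direction under the type-preserving isometry $\sigma\to c$. The type-preserving automorphisms have finitely many orbits of chambers, so $g$ can be chosen with $k$ independent of $s$ and $t$.

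We obtain $N(s)$ elements of $\cA$, one for each $t\in T_s$, whose supports in $T_{s+k}$ are nonempty and disjoint. Their subproducts give $2^{N(s)}$ permutations.
\end{proof}

\subsection{There are few isomorphisms}
An isomorphism of graphs $Y_a\to Y_b$ preserves links, hence the angles of the chambers, so it extends to a simplicial isometry. Fix $b\in\cA$ and a point $o'\in Y_b$. Let $E^\pm$ be the set of restrictions to $X^\pm$ of the isomorphisms $Y_a\to Y_b$ that send $o$ to $o'$, where $a$ ranges over $\cA$.

\begin{prop}\label{prop:few}
As $s\to+\infty$, the elements of $E^+$ have at most $e^{o(N(s))}$ distinct restrictions to $T_s$. The same holds for $E^-$.
\end{prop}
\begin{proof}
By symmetry it is enough to treat $E^+$. We shall find a small set of chambers from which $T_s$ can be recovered by taking convex hulls inside $X^+$.

Put $\theta=\pi/m<\pi/2$, and fix a horizontal wall of $A$, at height $h>0$. For large $s$, consider the points
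\[w_0=(s',h),\qquad w_1=(s',s'\tan\theta),\qquad\text{where } 0\leq s'-s-h\cot\theta\leq 1 .\]
We choose $s'$ so that $w_0$ is interior to an edge and $w_1$ is interior to a chamber $c_1$. Let $c_0$ be the chamber of $A$ just above $w_0$. For $i=0,1$, let $S_i$ be the set of chambers of $X$ that retract onto $c_i$. They are contained in $X^+$. Each chamber of $S_0$ lies in an apartment containing $\sigma$, and is therefore at bounded distance from $T_s$. Hence $|S_0|=O(N(s))$ and $\log|S_0|=O(s)$. Say that $c\in S_0$ and $c'\in S_1$ are \emph{compatible} if some apartment contains $\sigma$, $c$ and $c'$.

\smallskip
\emph{Step 1. There is a set $P\subset S_1$ with $|P|=O(s2^{-\varepsilon s}N(s))$, where $\varepsilon>0$ does not depend on $s$, such that every chamber of $S_0$ is compatible with a chamber of $P$.}

By (B1) and (B3), compatibility defines a biregular bipartite graph on $S_0\sqcup S_1$. Let $\Delta$ be the degree of the elements of $S_1$. The line through $o$ and $w_1$ is parallel to a wall, and its distance to $w_0$ is at least $s\sin\theta$. So there are $j\geq\varepsilon s$ parallel walls that separate $\sigma\cup c_1$ from $c_0$. Given $c'\in S_1$, apply (B2) to the copies of these walls in an apartment containing $\sigma$ and $c'$. We get $2^j$ apartments that contain $\sigma$ and $c'$, and whose chambers above $c_0$ are distinct. Thus $\Delta\geq 2^{\varepsilon s}$.

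Each $c\in S_0$ is compatible with a proportion $\Delta/|S_0|$ of $S_1$. Choose $n$ elements of $S_1$ uniformly and independently. The probability that some $c\in S_0$ is compatible with none of them is at most $|S_0|e^{-n\Delta/|S_0|}$. This is less than $1$ as soon as $n>\Delta^{-1}|S_0|\log|S_0|$, which gives $P$.

\smallskip
\emph{Step 2. If $\varphi,\psi\in E^+$ agree on $\sigma\cap X^+$ and on the chambers of $P$, then they agree on $T_s$.}

Let $\Phi\subset X^+$ be the closed set where they agree. It has two properties.
\begin{enumerate}[(a)]
\item A geodesic of $X$ that is contained in $X^+$ and has its endpoints in $\Phi$ is contained in $\Phi$. This follows from Lemma \ref{lem:glue} and the uniqueness of geodesics in $Y_b$.
\item If $\Phi$ contains a nonempty open subset of a chamber $c$, then it contains $c\cap X^+$. Indeed, $\varphi$ and $\psi$ then map $c\cap X^+$ isometrically into the same chamber.
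\end{enumerate}

Let $c\in S_0$, let $w\in c$ be the point above $w_0$, and let $f$ be the edge containing $w$. Exactly one chamber on $f$ does not belong to $S_0$, namely the one closest to $\sigma$. By thickness, $f$ lies in a second chamber $\tilde c\in S_0$. Take chambers of $P$ compatible with $c$ and with $\tilde c$, and let $x$ and $\tilde x$ be their points above $w_1$. The geodesics $[w,x]$ and $[w,\tilde x]$ both retract isometrically onto the vertical segment $[w_0,w_1]$. So they lie in $X^+$ and are perpendicular to $f$, and they start in the different chambers $c$ and $\tilde c$. Their union is thus a geodesic, and by (a) it lies in $\Phi$. The same holds for the nearby parallel geodesics, so $c\subset\Phi$ by (b).

Now let $z\in T_s$. Choose an apartment containing $\sigma$ and $z$, and identify it with $A$ by $\rho$. By (a), the trace of $\Phi$ on it is a closed convex subset of $A^+$. This trace contains $o$ and $c_0$, so it has nonempty interior. By (b), its boundary is contained in the union of $\ell$ and the walls. It is therefore the intersection of $A^+$ with a family of half-apartments. Let $\{\lambda\leq C\}$ be one of them, with $\lambda$ a linear form. By the choice of $s'$, the vectors $(s,0)$ and $w_0-(s,0)$ both have argument in $[0,\theta]$, and $\lambda$ does not change sign on this cone. So $\lambda(s,0)$ lies between $\lambda(o)$ and $\lambda(w_0)$, and is at most $C$. Hence $z\in\Phi$.

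\smallskip
Finally, an element of $E^+$ sends each chamber of $P$ to a chamber at distance $O(s)$ from $o'$. Since $Y_b$ has bounded degree, this can be done in $e^{O(s)}$ ways. By Steps 1 and 2, the number of restrictions to $T_s$ is at most $\exp O(s^22^{-\varepsilon s}N(s))$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dim2}}
By Lemma \ref{lem:glue}, it suffices to count the isomorphism classes of the $Y_a$ for $a\in\cA$. Fix $b$ and $o'$ as above, and let $\mathcal C$ be the set of $a\in\cA$ for which there is an isomorphism $\varphi\colon Y_a\to Y_b$ with $\varphi(o)=o'$. The restrictions $\varphi^\pm\in E^\pm$ are injective and satisfy $\varphi^+=\varphi^-\circ a$ on $T$. So their values on $T_{s+k}$ determine $a$ on $T_{s+k}$. As $N(s+k)=O(N(s))$, Propositions \ref{prop:many} and \ref{prop:few} show that $\mathcal C$ is contained in a subset of $\cA$ of Haar measure at most $e^{o(N(s))}2^{-N(s)}$. Letting $s\to\infty$ among the multiples of $s_0$, we see that $\mathcal C$ is a null set.

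For a given $b$, only countably many points $o'$ occur, finitely many in each chamber. Thus $\{a\in\cA: Y_a\simeq Y_b\}$ is null for every $b$, and there are uncountably many isomorphism classes.

To get the exact cardinality, fix a vertex $v$ of $\sigma$. The map $a\mapsto (Y_a,v)$ is continuous from $\cA$ to the metrizable space of isomorphism classes of rooted graphs. Its image is compact and uncountable, so it has cardinality $2^{\aleph_0}$. Forgetting the root is countable-to-one, which ends the proof. \qed

\section{Groups over non-archimedean local fields}\label{sec:three}

In this section local fields are commutative. If $K$ has residual characteristic $p$ and normalized valuation $v$, we put $e(K)=v(p)\in\N\cup\{\infty\}$. Every irreducible building of dimension at least $3$ is the Bruhat-Tits building $X(\bG,K)$ of an adjoint absolutely simple group $\bG$ over a non-archimedean local field $K$ (\cite{T86}, \cite[Chapter 28]{W}). The dimension is the $K$-rank of $\bG$, and $\bG(K)$ is transitive on chambers. Our references for these buildings are \cite{BT,T79}.

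\subsection{Buildings of characteristic $0$ are isolated}
The \emph{rank} of a finite group is the least $d$ such that all its subgroups can be generated by $d$ elements. For a graph $Y$, let $d_r(Y)$ be the supremum, over the vertices $y$, of the rank of the group induced by the stabilizer $\Aut(Y)_y$ on the combinatorial ball $B(y,r)$. This invariant detects ramification.

\begin{lem}\label{lem:rank}
Let $X=X(\bG,K)$ have dimension at least $3$.
\begin{enumerate}
\item If $K$ has characteristic $0$, then $\sup_r d_r(X)<\infty$.
\item For every $d\in\N$ there is $r$, depending only on $d$ and on the type of $X$, such that $e(K)\geq d$ implies $d_r(X)\geq d$.
\end{enumerate}
In particular, whether $K$ has characteristic $0$ depends only on the graph $X$.
\end{lem}
\begin{proof}
(1) The group $\Aut(X)$ acts faithfully on the spherical building of $\bG$. In characteristic $0$, every automorphism of the latter comes from an automorphism of $\bG$ that is semilinear over an automorphism of $K$ \cite[5.8--5.10]{T74}. Since $\Aut(K)$ is finite, $\bG(K)$ has finite index in $\Aut(X)$. The vertex stabilizers in $\bG(K)$ are compact $p$-adic Lie groups, so their finite continuous quotients have bounded rank \cite[Chapter 8]{DDMS}. They form finitely many conjugacy classes, and (1) follows.

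(2) Let $\bS$ be a maximal split torus, with apartment $A$. Choose a simple relative root $\alpha$ such that $2\alpha$ is not a root. Its root group $U$ is a $K$-vector space on which $\bS$ acts through $\alpha$. The half-apartments of $A$ of the form $\{\alpha\geq \mathrm{const}\}$ make an increasing sequence $(D_i)_{i\in\Z}$, and they are exactly the fixed sets in $A$ of the nontrivial elements of $U$. The pointwise stabilizers $U_i\subset U$ of the $D_i$ thus form a strictly decreasing sequence of compact open subgroups.

As $\bG$ is adjoint, there is a cocharacter $\lambda$ of $\bS$ with $\alpha(\lambda(t))=t$. The element $\lambda(t)$ acts on $A$ by a translation proportional to $v(t)$. Hence there is an integer $j\geq 1$ such that $tU_0=U_{jv(t)}$ for all $t\in K^\times$. If $e(K)\geq d$ we get $pU_0\subset U_d$, so $U_0/U_d$ is an $\F_p$-vector space of dimension at least $d$.

Choose vertices $y\in\partial D_0$ and $y'\in\partial D_d$ at distance at most $r$, where $r$ depends only on $d$ and on the type. The group $U_0$ fixes $y$, and the stabilizer of $y'$ in $U_0$ is $U_d$. So the group induced by $U_0$ on $B(y,r)$ surjects onto $U_0/U_d$, and needs at least $d$ generators.
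\end{proof}

\begin{prop}\label{prop:zero}
If $X=X(\bG,K)$ has dimension at least $3$ and $K$ has characteristic $0$, then $X$ is LG-rigid.
\end{prop}
\begin{proof}
Fix an integer $d>\sup_r d_r(X)$, and take $r$ as in Lemma \ref{lem:rank}(2). By (G3), there is $R\geq 3$ such that $d_r(Y)\leq d_r(X)$ whenever $Y$ is $R$-locally $X$. If such a $Y$ is also $3$-simply connected, Lemma \ref{lem:local} shows that it is a building $X(\bG',K')$ of the same type as $X$. Since $d_r(Y)<d$, we have $e(K')<d$.

Only finitely many pairs $(\bG',K')$ can occur. Indeed, a panel of $Y$ lies in at least $q'+1$ chambers, where $q'$ is the order of the residue field of $K'$. So $q'$ and $e(K')$ are bounded, and $K'$ belongs to a finite list of fields of characteristic $0$. Put $n=\dim X$. By the tables in \cite[\S 4]{T79}, the absolute rank of $\bG'$ is bounded in terms of $n$, unless $\bG'=\PGL(n+1,D)$ for a central division algebra $D$. In that case panels lie in $q'^{\,\deg D}+1$ chambers, so the absolute rank is again bounded. Lastly, a semisimple group has finitely many forms over a $p$-adic field \cite[III.4]{Se}.

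By (G3) we can increase $R$ so as to exclude the buildings in this finite list that are not isomorphic to $X$. We conclude by (G1).
\end{proof}

\subsection{Buildings of positive characteristic are limits}
The rest of this section is devoted to the following statement. We use ultraproducts, which allow us to handle all groups at once, including the wildly ramified ones.

\begin{prop}\label{prop:p}
Let $X=X(\bG,K)$ have dimension at least $3$, with $K=\F_q((t))$. For every $R$ there is a building $X(\bG',K')$, with $K'$ of characteristic $0$, that is $R$-locally $X$.
\end{prop}

Let $\Q_q$ be the unramified extension of $\Q_p$ with residue field $\F_q$, and $K_n=\Q_q(p^{1/n})$. Then $\OO_{K_n}/(p)\simeq\F_q[t]/(t^n)$. We write $v$ for the normalized valuations of $K$ and $K_n$, and for their extensions to finite field extensions. Fix a nonprincipal ultrafilter $\omega$ on $\N$; ``almost all'' refers to $\omega$. Put
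\[V=\Big\{(x_n)\in\prod\nolimits_\omega K_n : \lim\nolimits_\omega v(x_n)>-\infty\Big\}.\]
This is a valuation ring containing the henselian valuation ring $\prod_\omega\OO_{K_n}$, so it is henselian. Its maximal ideal is defined by $\lim_\omega v(x_n)=+\infty$. By the isomorphisms above its residue field is $K$, with $t$ the class of $(p^{1/n})_n$.

Let $L/K$ be a finite Galois extension, with group $\Gamma$, that splits a maximal $K$-torus of $\bG$ containing a maximal $K$-split torus. Since $V$ is henselian, $L$ lifts to a finite \'etale local $V$-algebra $W$, which is henselian and Galois with group $\Gamma$. It is the integral closure of $V$ in a Galois extension of $\prod_\omega K_n$. This extension has the form $\prod_\omega L_n$, where $L_n/K_n$ is Galois with group $\Gamma$ for almost all $n$. Looking at characteristic polynomials, we see that $W$ consists of the $(x_n)\in\prod_\omega L_n$ with $\lim_\omega v(x_n)>-\infty$. The function $\lim_\omega v(x_n)$ induces a valuation of $L$ extending that of $K$, which must be $v$. The values lie in the discrete set $|\Gamma|^{-1}\Z$, so
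\begin{equation}\label{eq:val}
v(x_n)=v(\bar x)\ \text{ for almost all $n$, whenever $(x_n)\in W$ has residue $\bar x\neq0$.}
\end{equation}

Let $\bH$ be the split adjoint group over $\Z$ with $\bH_L\simeq\bG_L$. Over a henselian local ring, reductive groups and isomorphisms between them lift from the residue field \cite[XXIV, 1.21]{SGA}. So $\bG$ lifts to a semisimple group scheme $\mathcal G$ over $V$, and our isomorphism lifts to $\bH_W\simeq\mathcal G_W$. This gives a cocycle $\Gamma\to\Aut(\bH)(W)$ whose reduction defines $\bG$. It is represented by cocycles $\Gamma\to\Aut(\bH)(L_n)$, which define $K_n$-forms $\bG_n$ of $\bH$. We have $\mathcal G(V)\subset\prod_\omega\bG_n(K_n)$, and $\mathcal G(V)\to\bG(K)$ is onto by smoothness. We shall prove that the buildings $X_n=X(\bG_n,K_n)$ converge to $X$.

We begin with the split buildings $Z=X(\bH,L)$ and $Z_n=X(\bH,L_n)$. Let $\bT$ be the standard torus of $\bH$ and $\mathcal N$ its normalizer. The buildings $Z$ and $Z_n$ have the same standard apartment $A=X_*(\bT)\otimes\R$. We fix a Weyl-invariant Euclidean metric on $A$, and take its origin as base point. Let $Z_\omega$ be the ultralimit of the pointed metric spaces $Z_n$.

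\begin{lem}\label{lem:split}
The group $\Aut(\bH)(W)\rtimes\Gamma$ acts on $Z_\omega$, and there is a surjective isometry $Z_\omega\to Z$ that is equivariant for the reduction map to $\Aut(\bH)(L)\rtimes\Gamma$.
\end{lem}
\begin{proof}
Over each of the fields $L$ and $L_n$, a root element $u_\alpha(\lambda)$ fixes $x\in A$ if and only if $\alpha(x)+v(\lambda)\geq0$, and the torus acts on $A$ by translations given by $v$. By \eqref{eq:val}, the root elements over $W$ therefore fix the same points of $A\subset Z_\omega$ as their reductions, and $\mathcal N(W)$ acts on $A$ through $\mathcal N(L)$.

Since $W$ is local, the kernel $J$ of $\bH(W)\to\bH(L)$ lies in the big cell. So it is generated by root elements and elements of $\bT(W)$ with trivial reduction, and it fixes $A$ pointwise. It also follows that $\bH(W)$ is generated by root elements and $\bT(W)$. Its elements thus move the base points by bounded amounts, and it acts on $Z_\omega$. From $Z_n=\bH(\OO_{L_n})A$ we get $Z_\omega=\bH(W)A$. As $J$ is normal, it acts trivially, and we obtain an action of $\bH(L)$ on $Z_\omega$.

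Let $x,x'\in A$ and $g\in\bH(L)$. By \cite[7.3.4]{BT} we can write $g=u\nu u'$, where $\nu\in\mathcal N(L)$, and $u$ and $u'$ are products of root elements fixing $x$ and $x'$ respectively. The distance from $x$ to $gx'$ is then $d_A(x,\nu x')$, both in $Z$ and in $Z_\omega$. So $gx\mapsto gx$ is a well-defined $\bH(L)$-equivariant isometry from $Z_\omega$ onto $Z$. It is also equivariant for $\Gamma$ and for the pinned automorphisms of $\bH$, since their action on $A$ does not depend on the field.
\end{proof}

We identify $Z_\omega$ with $Z$, and from now on $\Gamma$ acts on $Z$ and $Z_n$ through the actions twisted by our cocycles. By \cite[2.6]{T79}, $X$ embeds $\bG(K)$-equivariantly in the fixed set $Z^\Gamma$, and $X_n$ embeds $\bG_n(K_n)$-equivariantly in $Z_n^\Gamma$. We scale the metrics of $X$ and $X_n$ so that these embeddings are isometric; their images are closed and convex.

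In the wildly ramified case $X$ can be smaller than $Z^\Gamma$. However, the visual boundaries satisfy
\begin{equation}\label{eq:boundary}
(\partial Z)^\Gamma\subset\partial X .
\end{equation}
Indeed, the parabolic subgroup stabilizing a point $\xi\in(\partial Z)^\Gamma$ is defined over $K$, so it contains the centralizer of a maximal $K$-split torus $\bS$. By the choice of $L$ and the conjugacy of such tori, it contains a maximal $K$-torus $\bT'\supset\bS$ that splits over $L$. Then $\xi$ is a $\Gamma$-fixed direction in $X_*(\bT')\otimes\R$, that is, a direction in $X_*(\bS)\otimes\R$. It is thus a limit point of every orbit of $\bS(K)$, and $\bS(K)$ preserves $X$.

\begin{lem}\label{lem:descent}
The ultralimit $X_\omega\subset Z$ of the subsets $X_n\subset Z_n$ is nonempty and isometric to $X$.
\end{lem}
\begin{proof}
Fix a point $x=(x_n)$ of $X$. The function
\[f(z)=\lim\nolimits_\omega\big(d(z_n,X_n)-d(x_n,X_n)\big)\]
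is $1$-Lipschitz on $Z$. It is invariant under $\mathcal G(V)$, hence under $\bG(K)$, so it is bounded on $X$. Suppose that $\lim_\omega d(x_n,X_n)=\infty$. Then the geodesics from $x_n$ to its projection on $X_n$ converge to a ray from $x$ along which $f$ tends to $-\infty$. This ray is fixed by $\Gamma$, by convexity of the displacement functions. By \eqref{eq:boundary} it lies in $X$, a contradiction.

So $X_\omega$ is a nonempty closed convex $\bG(K)$-invariant subset of $Z^\Gamma$. In particular it is unbounded, and almost all $X_n$ have positive dimension. Any two points of $X_\omega$ then lie on a geodesic line in $X_\omega$. By \eqref{eq:boundary} both ends of this line are in $\partial X$, so the convex function $d(\cdot,X)$ is bounded, hence constant, on the line. It is therefore constant on $X_\omega$. Likewise $d(\cdot,X_\omega)$ is bounded on $X$ by invariance, hence constant on $X$. Both constants equal $d(X,X_\omega)$, so the nearest point projections between $X$ and $X_\omega$ are mutually inverse. Being $1$-Lipschitz, they are isometries.
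\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:p}]
It remains to pass from metric to combinatorial convergence. The dimension of $\bG_n$ and the residue field of $K_n$ do not depend on $n$. So the graphs $X_n$ have uniformly bounded degree, and almost all have the same type. Let $\lambda_n$ be the diameter of a chamber of $X_n$, and $\lambda=\lim_\omega\lambda_n$.

Suppose that $\lambda=0$. Take a unit segment of $X_n$ starting at a base point and perpendicular to a family of parallel walls, and apply (B2) to the walls that meet its first half. In the limit, a unit sphere of $X_\omega$ contains arbitrarily many points at mutual distance at least $1$. This is impossible, since $X$ is proper. If $\lambda=\infty$, then $X_\omega$ is a finite union of convex subsets of Euclidean spaces, because a ball of radius $\lambda_n$ in $X_n$ meets a bounded number of chambers. This is impossible too, since $X$ has exponential growth.

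Hence $0<\lambda<\infty$, and $X_\omega$ is a simplicial complex. For each $R$, its combinatorial ball of radius $R+1$ around a fixed vertex is isomorphic to such a ball in $X_n$, for almost all $n$. By thickness, the open chambers of $X_\omega$ and of $X$ are the connected components of the set of points with a Euclidean neighbourhood. The isometry of Lemma \ref{lem:descent} is therefore simplicial. Since $\bG_n(K_n)$ is transitive on chambers, almost all $X_n$ are $R$-locally $X$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Assume first that $X$ is irreducible. If it is a tree, or if it has dimension $2$ and $\Aut(X)$ is discrete, it is LG-rigid by (G2). If it has dimension at least $3$ and characteristic $0$, it is LG-rigid by Proposition \ref{prop:zero}.

In the remaining cases there is, for every $R$, an irreducible building $Y_R$ that is $R$-locally $X$ and not isomorphic to $X$. In dimension $2$ this is Theorem \ref{thm:dim2}. In higher dimension it follows from Proposition \ref{prop:p} and the last assertion of Lemma \ref{lem:rank}. As $Y_R$ is $3$-simply connected, (G1) shows that $X$ is not LG-rigid.

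Now let $X=X_1\times\dots\times X_k$ be any cocompact building. If its factors are LG-rigid, so is $X$, by Lemma \ref{lem:product}. If, say, $X_1$ is not, take $Y_R$ as above for $X_1$. The building $Y_R\times X_2\times\dots\times X_k$ is $4$-simply connected and $R$-locally $X$. It is not isomorphic to $X$, because it has fewer factors isomorphic to $X_1$. By (G1), $X$ is not LG-rigid. \qed

\end{document}
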